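# The Sykes–Essam identity without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grimmett and Li proved that $p_u(G_1)+p_c(G_2)=1$ for site percolation on a quasi-transitive matching pair. In particular $p_u+p_c=1$ on quasi-transitive plane triangulations. We prove this identity, with no symmetry and no bound on degrees, for every plane triangulation of isoperimetric dimension at least 5. Every non-amenable plane triangulation satisfies $p_c<\frac12<p_u=1-p_c$, which solves a problem of Benjamini. The main tool is a bound on the number of disjoint crossings at $p=\frac12$ in an arbitrary plane graph, obtained from longest common subsequences of random words. For general matching pairs we give a formula for $p_u$ under a hypothesis weaker than quasi-transitivity, and show that non-amenability alone does not imply the identity.

## 1. Introduction

### Setting

A *mosaic* $M$ is an infinite connected simple graph drawn in the plane so that every compact set meets finitely many vertices and edges, and every face is the interior of a cycle. The definition is topological, so it covers both the Euclidean and the hyperbolic plane. A *plane triangulation* is a mosaic whose faces are triangles. Degrees and face sizes may be unbounded.

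Split the faces of $M$ into two classes, and form $G_i$ by drawing all diagonals inside each face of class $i$. Then $(G_1,G_2)$ is a *matching pair*. The *matching graph* $M_*$ has the diagonals of all faces. For a triangulation, $G_1=G_2=M_*=M$.

Under $\mathbb P_p$, vertices are independently open with probability $p$ and otherwise closed. Let $N$ be the number of infinite open clusters, and $\theta_v(p)$ the probability that $v$ lies in one. As in [GL],
$$p_c=\inf\{p:\mathbb P_p(N\ge1)=1\},\qquad p_u=\inf\{p:\mathbb P_p(N=1)=1\}.$$

Write $\partial S$ for the set of vertices outside $S$ with a neighbour in $S$, and $\bar S=S\cup\partial S$. For $h>0$ and $0<\beta\le1$, a graph *satisfies* $I(\beta,h)$ if it has a vertex $o$ such that
$$|\partial S|\ge h|S|^\beta\quad\text{for every finite connected }S\ni o .$$
A graph is *non-amenable* if its vertex Cheeger constant $h=\inf_S|\partial S|/|S|$ is positive. It then satisfies $I(1,h)$. For bounded degrees, this notion agrees with the edge version used in [GL].

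### Previous results

The main theorem of Grimmett and Li [GL, Theorem 1.1] extends an observation of Sykes and Essam [SE]. It states that
$$p_u(G_1)+p_c(G_2)=1 \tag{1}$$
for quasi-transitive matching pairs. Li [L1] proved (1) for $(G,G_*)$ when $G$ is semi-transitive with minimum degree at least 7.

Without symmetry, one inequality is known. Glazman, Harel and Zelesko [GHZ] proved that $N\in\{0,\infty\}$ almost surely for $p\le\frac12$ on every locally finite planar graph. Li [L2] proved $p_u\ge1-p_c$ for a class of planar graphs that includes all mosaics.

Since $p_c\le p_u$, equality requires $p_c\le\frac12$. Benjamini and Schramm [BS1] conjectured this bound for triangulations without logarithmically small cutsets. For transitive non-amenable triangulations they proved $p_c<\frac12$ [BS2], by a method that extends to unimodular random graphs. Benjamini [B, §2.1] posed the problem of removing transitivity. He also conjectured that transient triangulations of bounded degree percolate at $\frac12$ [B, Conjecture 2.1].

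To my knowledge, the best bounds without symmetry were the following.

- Any graph with Cheeger constant $h$ has $p_c\le1/(1+h)$ [BS1].
- Haslegrave and Panagiotis [HP] proved $p_c<\frac12$ for plane graphs of minimum degree 7, and $p_c\le(2+h)/(3+3h)$ for minimum degree 6.
- Peled [P] proved $p_c\le1-\varepsilon_0$ for transient triangulations of bounded degree, with $\varepsilon_0$ a very small universal constant.
- Georgakopoulos and Panagiotis [GP] obtained the bound $\frac12$ for such triangulations for *bond* percolation.

The two bounds involving $h$ reach $\frac12$ only when $h\ge1$.

### New results

**Theorem 1.** *Let $G$ be a plane triangulation satisfying $I(\beta,h)$.*

*(a) If $\beta\ge0.785$, then $G$ almost surely has an infinite open cluster at $p=\frac12$, and*
$$p_u(G)+p_c(G)=1.$$

*(b) If $\beta=1$, then $p_c(G)\le\frac12-\varepsilon(h)$, where $\varepsilon(h)>0$ depends only on $h$. In particular, every non-amenable plane triangulation satisfies*
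$$p_c<\tfrac12<p_u=1-p_c.$$

Part (b) solves Benjamini's problem. Part (a) proves the Benjamini–Schramm conjecture in isoperimetric dimension at least 5, which corresponds to $\beta=4/5$.

The exponent arises as follows. Let $L(i,j)$ be the expected length of a longest common subsequence of two independent uniform binary words of lengths $i$ and $j$. Concatenation gives $L(i+i',j+j')\ge L(i,j)+L(i',j')$. Hence the Chvátal–Sankoff constant
$$\gamma=\lim_n L(n,n)/n=\sup_n L(n,n)/n$$
exists. Chvátal and Sankoff [CS] proved $\gamma<1$, and Lueker [Lu] proved $\gamma\le0.826280$. Put
$$s_0=\log_2(2/\gamma),\qquad\text{so that } s_0>1.275 \text{ and } 1/s_0<0.785.$$

Theorem 1 follows immediately from the next two theorems.

**Theorem 2.** *Let $G=M_*$ for a mosaic $M$. Then $G$ almost surely has an infinite open cluster at $p=\frac12$ if either*

*(a) $G$ satisfies $I(\beta,h)$ with $\beta>1/s_0$, or*

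*(b) there is a random infinite self-avoiding path $R$ from a vertex $o$ with $\sum_v\mathbb P(v\in R)^s<\infty$ for some $s\in(1,s_0)$.*

*Moreover, if $G$ satisfies $I(1,h)$, then $p_c(G)\le\frac12-\varepsilon(h)$.*

**Theorem 3.** *Let $(G_1,G_2)$ be a matching pair derived from a mosaic $M$. Assume that either*

*(i) $M$ is a triangulation, or*

*(ii) for each $p$, the numbers $\theta_v(p)$ for $G_1$ are all zero or are bounded away from zero.*

*Then $p_u(G_1)=\max\{p_c(G_1),\,1-p_c(G_2)\}$.*

Condition (ii) holds for quasi-transitive and semi-transitive graphs. So the inequality "$\ge$" in (1) needs only (ii), and equality then holds whenever $p_c(G_1)<p_u(G_1)$. On the other hand, Theorem 1 does not extend to all matching pairs.

**Proposition 4.** *There is a non-amenable mosaic $M$ with bounded degrees and face sizes such that $p_u(M)+p_c(M_*)\ge1.05$.*

For bounded degrees, transience is equivalent to condition (b) of Theorem 2 with $s=2$. Our method does not reach $s=2$, nor isoperimetric exponents $\beta\le1/s_0$.

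Apart from textbook tools, the only outside input to the proofs is the bound on $\gamma$. The non-amenable case needs only $\gamma<1$.

### Two planar facts

**(P1)** If $C$ is a finite connected set in $M_*$, then its boundary $\partial C$ in $M_*$ contains a cycle of $M$ surrounding $C$.

Indeed, the union of $C$ with the open edges and faces of $M$ incident to $C$ is a bounded face of the finite plane graph $M[\partial C]$. Every bounded face of a finite plane graph is enclosed by a cycle. In particular, every bounded set is surrounded by a cycle of $M$.

**(P2)** Paths in $G_1$ and $G_2$ with no common vertex are disjoint as curves. This applies in particular to the pair $(M,M_*)$.

## 2. Disjoint crossings at $p=\frac12$

In Sections 2–4, $p=\frac12$, and we call the two states *colours*.

A *network* is a finite multigraph $H$ drawn in the sphere, with two distinct non-adjacent *terminals* $a,b$ and an auxiliary arc $e$ from $b$ to $a$ that meets $H$ only at its ends. The other vertices are *inner*, and only they are coloured.

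A *crossing* is a self-avoiding path from $a$ to $b$. It is *monochromatic* if its inner vertices have one colour. Crossings are *disjoint* if they share no inner vertex. Let $T(H)$ be the maximum number of disjoint monochromatic crossings.

For a crossing $P$, let $D(P)$ be the closed disc to the right of the oriented Jordan curve $P\cup e$. Write $P\le Q$ if $D(P)\subseteq D(Q)$. A vertex is *above* $P$ if it is not in $D(P)$. A crossing is above $P$ if all its inner vertices are. We use two standard consequences of the Jordan curve theorem.

- Of two disjoint crossings, one is above the other. Which one is determined by the cyclic order at $a$ of $e$ and their first edges. It is equally determined by the cyclic order at $b$ of $e$ and their last edges.
- A subgraph that contains a crossing contains a lowest one.

Let $P_1$ be the lowest monochromatic crossing, and $P_{j+1}$ the lowest monochromatic crossing above $P_j$, for as long as there is one. This is well defined because crossings of different colours are disjoint, hence comparable. By convention, everything is above $P_0$. Let $W(H)$ be the binary word listing the colours of $P_1,P_2,\dots$.

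Part (b) of the next lemma is a form of the colour switching of Aizenman, Duplantier and Aharony [ADA].

**Lemma 5.** *(a) If $Q_1<\dots<Q_k$ are disjoint monochromatic crossings, their colours form a subsequence of $W(H)$. In particular, $W(H)$ has length $T(H)$.*

*(b) Given $T(H)=t$, the word $W(H)$ is uniform on $\{0,1\}^t$.*

*Proof.* (a) We find $0=j_0<j_1<\dots<j_k$ such that, for $i\ge1$, $P_{j_i}\le Q_i$ and these two crossings have the same colour.

Given $j_{i-1}$, the crossing $Q_i$ is above $P_{j_{i-1}}$. Let $j$ be maximal such that $Q_i$ is above $P_{j-1}$. Then $j>j_{i-1}$, the crossing $P_j$ exists, and $P_j\le Q_i$. If $P_j$ and $Q_i$ were disjoint, $Q_i$ would be above $P_j$, contradicting maximality. So they share an inner vertex, and hence a colour. Take $j_i=j$.

(b) Fix $0\le j<t$. On the event $\{T(H)=t\}$, reverse the colours of all vertices above $P_j$.

The crossings $P_1,\dots,P_j$ do not change: they remain monochromatic, and any lower competitor lies in $D(P_j)$, where no colour changed. The family of monochromatic crossings above $P_j$ does not change either.

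We thus have a measure-preserving involution of $\{T(H)=t\}$ that reverses exactly the letters $j+1,\dots,t$. These operations generate a group acting transitively on $\{0,1\}^t$. ∎

The next lemma is the key step.

**Lemma 6 (series inequality).** *Partition the vertices of $H$ into connected sets $A\ni a$ and $B\ni b$. Form $H_1$ by contracting $B$ to $b$, and $H_2$ by contracting $A$ to $a$. Suppose the terminals are non-adjacent in both. Then*
$$\mathbb E\,T(H)\le\frac\gamma2\big(\mathbb E\,T(H_1)+\mathbb E\,T(H_2)\big).$$

*Proof.* Stop each $P_j$ at its first visit to $B$. This gives disjoint monochromatic crossings of $H_1$ with the same colours. They have the same first edges, and therefore the same order. By Lemma 5(a), $W(H)$ is a subsequence of $W(H_1)$. Starting each $P_j$ at its last visit to $A$ and using last edges shows that $W(H)$ is also a subsequence of $W(H_2)$.

The networks $H_1$ and $H_2$ share no inner vertex. By Lemma 5(b), their words are independent and uniform given their lengths. Hence
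$$\mathbb E\,T(H)\le\mathbb E\,L\big(T(H_1),T(H_2)\big).$$
Finally, $2L(i,j)=L(i,j)+L(j,i)\le L(i+j,i+j)\le\gamma(i+j)$. ∎

Given a function $m\ge0$ on vertices, the *weight* of a path or cycle is the sum of $m$ over its vertices. Terminals have weight zero.

**Proposition 7.** *For $1<s<s_0$ there is $K=K(s)\ge1$ with the following property. If every crossing of a network $H$ has $m$-weight at least 1, then*
$$\mathbb E\,T(H)\le K\sum_v m(v)^s.$$

*Proof.* Since $2^{-s}>\gamma/2$, we can choose $\delta\in(0,\frac12)$ with $(\frac12-\delta)^s\ge\gamma/2$. Put $K=\delta^{-s}$.

We use induction on the number of inner vertices. The claim is trivial if there is no crossing. So assume there is one, and discard the components not containing the terminals.

Suppose $m(v)>\delta$ for some $v$. Then $T(H)\le T(H-v)+1$ and $1\le Km(v)^s$, so the claim follows by induction. We may therefore assume $m\le\delta$.

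Let $d(v)$ be the least weight of a path from $a$ to $v$, so that $d(b)\ge1$. Let $B$ be the component of $b$ in $\{d>\frac12\}$, and let $A$ be its complement. The set $\{d\le\frac12\}$ is connected, and every component of $\{d>\frac12\}$ is adjacent to it. Hence $A$ is connected. Form $H_1$ and $H_2$ as in Lemma 6.

- A crossing of $H_1$ comes from a path from $a$ to some $w\in B$. Its weight is at least $d(w)-m(w)>\frac12-\delta$.
- A crossing of $H_2$ comes from a path to $b$ from some $u\in A$ adjacent to $B$. Such a vertex has $d(u)\le\frac12$, so the weight is at least $\frac12$.

In particular, both graphs have non-adjacent terminals and at least one inner vertex. Their inner vertices partition those of $H$, so each has fewer than $H$. Apply the induction hypothesis to each, with weights $m/(\frac12-\delta)$. Lemma 6 gives
$$\mathbb E\,T(H)\le\frac\gamma2\Big(\frac12-\delta\Big)^{-s}K\sum_v m(v)^s\le K\sum_v m(v)^s.\qquad∎$$

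## 3. Monochromatic cycles

**Proposition 8.** *For $1<s<s_0$ there is $c_s>0$ with the following property. Let $H$ be a finite connected plane graph avoiding a point $z$. Suppose every cycle of $H$ surrounding $z$ has $m$-weight at least 1, and $\sum_v m(v)^s\le\mathcal E$. Then*
$$\mathbb P(\text{some monochromatic cycle of $H$ surrounds }z)\le2\exp\big(-c_s\,\mathcal E^{-1/(s-1)}\big).$$

*Proof.* Assume some cycle surrounds $z$. Let $k$ be the largest integer with $4^sKk^{s-1}\mathcal E\le\frac12$. It suffices to bound the probability by $2^{-k}$ when $k\ge1$. We construct $k$ independent networks that every surrounding cycle must cross.

*Step 1: truncation.* The vertices with $m(v)>1/(4k)$ have total weight at most $(4k)^{s-1}\mathcal E\le\frac12$. Put $\mu=0$ on these vertices and $\mu=4km$ elsewhere. Then $\mu\le1$, every cycle surrounding $z$ has $\mu$-weight at least $2k$, and
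$$\sum_v\mu(v)^s\le(4k)^s\mathcal E\le\frac{k}{2K}. \tag{2}$$

*Step 2: an angular coordinate.* Lift $H$, with its weights and colours, to the universal cover of $\mathbb R^2\setminus\{z\}$. The lift $\tilde H$ is a connected periodic plane graph in a horizontal strip. Let $\sigma$ be the deck translation by one period to the right.

Let $\rho(u,v)$ be the least $\mu$-weight of a path from $u$ to $v$ in $\tilde H$, not counting $u$. Fix a vertex $v_0$ and put
$$\phi(v)=\inf_{j\in\mathbb Z}\big\{2kj+\rho(\sigma^jv_0,v)\big\}.$$
A closed walk in $H$ winding $j$ times around $z$ decomposes into cycles and back-and-forth steps, and at least $|j|$ of the cycles surround $z$. So $\rho(\sigma^jv_0,v)+\rho(v,v_0)\ge2k|j|$, and $\phi$ is finite. By its definition,
$$\phi(\sigma v)=\phi(v)+2k,\qquad \phi(v)\le\phi(u)+\mu(v)\quad\text{for adjacent }u,v. \tag{3}$$

*Step 3: cutting.* By (3), $\phi$ tends to $-\infty$ on the left of the strip and to $+\infty$ on the right. For $i\in\mathbb Z$, let $A_i$ be the infinite component of $\{\phi\le2i\}$, and let $B_i$ be the infinite component of $\tilde H-A_i$. Since $\tilde H$ is connected and periodic, both are unique. The set $A_i$ contains all vertices far enough left, and $B_i$ contains all vertices far enough right.

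The sets $B_i$ decrease, and $B_{i+k}=\sigma B_i$. The complement of $B_i$ is connected, since it consists of $A_i$ and components attached to $A_i$. If $uv$ is an edge with $u\notin B_i$ and $v\in B_i$, then $u\in A_i$, and so
$$\phi(u)\le2i<\phi(v). \tag{4}$$

For $0\le i<k$, form $H_i$ by contracting the complement of $B_i$ to $a$, and $B_{i+1}$ to $b$. Its set of inner vertices, $B_i\setminus B_{i+1}$, is finite. It is enough to contract large finite connected parts of the two infinite sets, and the auxiliary arc can then be routed around the outside of the strip.

A crossing of $H_i$ comes from a path $u,v_1,\dots,v_n,w$ in $\tilde H$. By (4), $\phi(u)\le2i$ and $\phi(w)>2i+2$. By (3),
$$\mu(v_1)+\dots+\mu(v_n)>2-\mu(w)\ge1.$$
So $H_i$ is a network in which every crossing has $\mu$-weight at least 1.

*Step 4: independence.* The inner vertex sets of $H_0,\dots,H_{k-1}$ partition $B_0\setminus\sigma B_0$. This set contains exactly one lift of each vertex of $H$, so its colours are independent and fair.

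A monochromatic cycle surrounding $z$ lifts to a monochromatic path joining the two ends of the strip. That path contains a crossing of every $H_i$. By Proposition 7, the AM–GM inequality and (2), the probability of such a cycle is at most
$$\prod_{i=0}^{k-1}\mathbb E\,T(H_i)\le\Big(\frac Kk\sum_{v\in H}\mu(v)^s\Big)^k\le2^{-k}.\qquad∎$$

## 4. Percolation at $\frac12$

Let $G=M_*$, and let $S\ni o$ be finite and connected in $G$. Let $F_S$ be the event that no vertex of $\partial S$ lies in an infinite open cluster of $G-S$. By the zero–one law, $G$ percolates almost surely as soon as $\mathbb P(F_S)<1$ for some $S$.

Let $\mathcal C(S)$ be the set of cycles of $M$ that avoid $S$ and surround $o$. By (P2), they surround all of $S$.

On $F_S$, the union of $S$ with the open clusters of $G-S$ meeting $\partial S$ is finite and connected, and its boundary is closed. By (P1), some cycle in $\mathcal C(S)$ is then closed.

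Any finitely many cycles of $\mathcal C(S)$ lie in a finite connected subgraph of $M-S$, because each can be joined through its exterior to one large cycle. Proposition 8 with $z=o$, and exhaustion, therefore give
$$\mathbb P(F_S)\le2\exp\big(-c_s\,\mathcal E^{-1/(s-1)}\big), \tag{5}$$
provided that every finite subfamily of $\mathcal C(S)$ admits weights $m$ with $\sum m^s\le\mathcal E$ giving each of its cycles weight at least 1.

**Proof of Theorem 2(b).** Put $m(v)=\mathbb P(v\in R)$ for $v\notin S$. By (P2), $R$ meets every cycle of $\mathcal C(S)$, so each has weight at least 1. As $S$ exhausts $G$, the sum $\sum_{v\notin S}m(v)^s$ tends to 0. By (5), $\mathbb P(F_S)\to0$. ∎

Theorem 2(a) follows from the next lemma. Its proof uses modulus duality and a level-set argument of the kind used by He and Schramm [HS].

**Lemma 9.** *Suppose $G=M_*$ satisfies $I(\beta,h)$ and $1/\beta<s<s_0$. There is $c=c(\beta,h,s)>0$ such that, for every finite connected $S\ni o$,*
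$$\mathbb P_{1/2}(F_S)\le2\exp\big(-c\,|\bar S|^{(s\beta-1)/(s-1)}\big).$$

*Proof.* For any finite $U$, one of $|U|$ and $|\partial U|$ is at least $|\bar U|/2$. So, with $h'=\min(h,1)/2$, we have $|\partial U|\ge h'|\bar U|^\beta$ for all finite connected $U\ni o$.

Fix a finite non-empty family $\mathcal C\subseteq\mathcal C(S)$, and let $q=s/(s-1)$. By the minimax theorem,
$$\max_{m\ge0,\ \|m\|_s\le1}\ \min_{\Pi\in\mathcal C}\ \sum_{v\in\Pi}m(v)=\min_\mu\|\mu\|_q, \tag{6}$$
where $\mu$ ranges over convex combinations of the indicator functions of the cycles in $\mathcal C$.

Fix such a $\mu$. Let $d(v)$ be the least $\mu$-weight of a path in $G$ from $o$ to $v$. Then $d=0$ on $S$. By (P2), $d\ge1$ at every vertex exterior to all cycles of $\mathcal C$.

So for $0\le t<1$, the set $U_t=\{d\le t\}$ is finite, connected and contains $S$. If $v\in\partial U_t$, then $t<d(v)\le t+\mu(v)$. Hence $\{t:v\in\partial U_t\}$ has Lebesgue measure at most $\mu(v)$.

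For $j\ge0$, put $n_j=2^j|\bar S|$ and
$$J_j=\{t\in[0,1):n_j\le|\bar U_t|<2n_j\}.$$
These intervals partition $[0,1)$. The sets $\bar U_t$ with $t\in J_j$ are nested, so their union $V_j$ has fewer than $2n_j$ vertices. By Hölder's inequality,
$$h'n_j^\beta\,|J_j|\le\int_{J_j}|\partial U_t|\,dt\le\sum_{v\in V_j}\mu(v)\le(2n_j)^{1/s}\|\mu\|_q.$$
Divide by $h'n_j^\beta$ and sum over $j$. Since $\beta>1/s$, this gives
$$1\le C|\bar S|^{1/s-\beta}\|\mu\|_q,\qquad C=C(\beta,h,s).$$
By (6), there are weights giving every cycle of $\mathcal C$ weight at least 1, with $\sum m^s\le C^s|\bar S|^{1-s\beta}$. Now apply (5). ∎

## 5. The strict inequality

We prove the last assertion of Theorem 2. The argument is an exploration with sprinkling, in the spirit of Benjamini, Nachmias and Peres [BNP].

Assume $I(1,h)$ and fix any $s\in(1,s_0)$. Lemma 9 gives $\mathbb P_{1/2}(F_S)\le2e^{-c|\bar S|}$, with $c>0$ depending only on $h$. We may take $c\le1$. Put $\kappa=c/3$.

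**Many boundary vertices can escape.** For $v\in\partial S$, let $\pi_v$ be the $\mathbb P_{1/2}$-probability that some neighbour of $v$ lies in an infinite open cluster of $G-\bar S$. The event $F_S$ says that no *open* vertex of $\partial S$ has such a neighbour. By the Harris inequality,
$$\mathbb P_{1/2}(F_S)\ge\prod_{v\in\partial S}\Big(1-\frac{\pi_v}2\Big)\ge\exp\Big(-\sum_{v\in\partial S}\pi_v\Big).$$
Hence $\sum_v\pi_v\ge3\kappa|\bar S|-\log2$.

Call $v\in\partial S$ *good for $S$* if $\pi_v\ge\kappa$. The other vertices contribute at most $\kappa|\bar S|$ to the sum. Therefore
$$\text{if }\kappa|\bar S|\ge1,\text{ then at least }\kappa|\bar S|\text{ vertices are good for }S. \tag{7}$$

**The exploration.** Choose an integer $r$ with $\kappa^3\sqrt r\ge16$, and put $\eta=\kappa/(4\sqrt r)$. Let $\omega$ and $\xi$ be independent site percolations of densities $\frac12-\eta$ and $\eta$. Their union has density $\frac12-\frac\eta2+\eta^2<\frac12$, which depends only on $h$. It remains to show that the union percolates.

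Fix a finite connected $S_0\ni o$ with $\kappa|\bar S_0|\ge1$. We build finite connected sets $S_0\subseteq S_1\subseteq\cdots$ such that, after $j$ steps:

- every vertex of $S_j\setminus S_0$ is open in $\omega$ or in $\xi$;
- $\omega$ has been examined only inside $\bar S_j$;
- $\xi$ has been examined at exactly $j$ vertices.

Stop if $\kappa|\bar S_j|\le j$. Otherwise, by (7), there is a vertex $v$ that is good for $S_j$ and at which $\xi$ is unexamined. Choose one by a fixed rule and examine $\xi(v)$.

If $v$ is closed in $\xi$, set $S_{j+1}=S_j$. If it is open, explore the $\omega$-open clusters of $G-\bar S_j$ adjacent to $v$, one vertex at a time. Continue until the exploration ends or $r$ vertices have been examined. Form $S_{j+1}$ by adding $v$ and the open vertices found. Every vertex examined in this exploration lies in $\bar S_{j+1}\setminus\bar S_j$.

At density $\frac12$, the exploration would examine $r$ vertices with probability at least $\kappa$, since $v$ is good. This event is a function of $r$ fresh independent bits. The relative entropy of a bit of density $\frac12-\eta$ with respect to a fair bit is at most $4\eta^2$. By Pinsker's inequality, lowering the density to $\frac12-\eta$ changes the probability by at most $\eta\sqrt{2r}\le\kappa/2$.

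So, given the past, $|\bar S_{j+1}|\ge|\bar S_j|+r$ with probability at least $\eta\kappa/2$. Until it stops, the process $\kappa|\bar S_j|-j$ therefore dominates a random walk with positive starting point and drift
$$\kappa r\cdot\frac{\eta\kappa}2-1=\frac{\kappa^3\sqrt r}8-1\ge1.$$
With positive probability this walk stays positive forever. Then $\bigcup_jS_j$ is infinite and connected. Removing the finite set $S_0$ leaves an infinite component, which is open in the union of $\omega$ and $\xi$. This completes the proof of Theorem 2. ∎

## 6. The uniqueness threshold

We prove Theorem 3. Open clusters are taken in $G_1$ and closed clusters in $G_2$. Put $p_*=\max\{p_c(G_1),1-p_c(G_2)\}$.

### The bound $p_u(G_1)\le p_*$

Let $p>p_*$. Almost surely $N\ge1$ and all closed clusters are finite.

As in [GL, §4], add a vertex inside each face, joined to all vertices of that face. Declare it open for faces of class 1 and closed for faces of class 2. This gives a triangulation with the same open and closed connections between original vertices.

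In this triangulation, take a finite connected set $S$ meeting two given infinite open clusters. Add to $S$ all closed clusters meeting $\bar S$. The resulting set is finite and connected, and its boundary is open. By (P1), an open cycle surrounds it. Both infinite clusters meet this cycle, so they coincide. Thus $N=1$ almost surely.

### The bound $p_u(G_1)\ge p_*$

Suppose that $p<p_*$ and $\mathbb P_p(N=1)=1$. Then $p\ge p_c(G_1)$, so $0<p<1-p_c(G_2)$. Hence there is also an infinite closed cluster almost surely. We derive a contradiction in each case.

**Case (i).** We use the arc-splitting idea of [GHZ]. Here $G_1=G_2=M$, so $M$ percolates at $p'=\min(p,1-p)\le\frac12$.

Let $\Gamma$ be a cycle bounding a closed disc $D$. An *arm* is an infinite self-avoiding path that starts on $\Gamma$ and then stays outside $D$. For a set $I$ of vertices of $\Gamma$, let $f(I)$ be the $\mathbb P_{p'}$-probability that no open arm starts in $I$. Choose $D$ so large that $f(\Gamma)<2^{-15}$.

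We have $f(\{v\})\ge\frac12$, and the Harris inequality gives $f(I\cup J)\ge f(I)f(J)$. Go around $\Gamma$ and cut off an arc as soon as its $f$-value falls below $\frac18$. That value is then at least $\frac1{16}$. After $j\le3$ arcs have been cut off, the remainder has $f<2^{4j-15}\le\frac18$. So $\Gamma$ splits into four consecutive arcs, each with $f<\frac18$.

Under $\mathbb P_p$, both colours have density at least $p'$. So with probability greater than $\frac12$, arcs 1 and 3 have open arms while arcs 2 and 4 have closed arms.

On this event, no open path outside $D$ joins the two open arms. Such a path, together with $D$ and initial parts of the open arms, would confine one closed arm to a bounded region. Closing the finitely many vertices of $D$ therefore gives $N\ge2$. Hence $\mathbb P_p(N\ge2)>0$, a contradiction.

**Case (ii).** The idea of replacing symmetry by a uniform lower bound on connection probabilities appears, for $\mathbb Z^2$, in work of Carstens [C]. Put $\theta=\inf_v\theta_v(p)>0$ and $\tau=\theta^2/4\le p$.

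Let $D$ be a closed disc bounded by a cycle of $M$, and let $z$ be an interior point. Let $G'$ be $G_1$ with the vertices in $D$ removed. The edges of $G'$ avoid $D$. All vertices in $D$ are closed with positive probability, so $G'$ almost surely has exactly one infinite open cluster.

The union of the finite open clusters of $G'$ adjacent to $D$ is almost surely finite. So all but finitely many vertices lie in the infinite cluster of $G'$ with probability at least $\theta/2$. Choose a cycle $v_0,v_1,\dots,v_n=v_0$ of $M$ that consists of such vertices and winds once anticlockwise around $D$. By the Harris inequality, each $v_i$ is joined to $v_0$ by an open path of $G'$ with probability at least $\tau$.

For a walk from $v_0$ to $v_i$, compare its total change of argument around $z$ with that of $v_0v_1\cdots v_i$. The difference is $2\pi\ell$ for an integer $\ell$. Let $E_i^+$ be the event that $G'$ has such an open walk with $\ell\ge0$. Let $E_i^-$ be the event that it has one with $\ell<0$. These events are increasing, and
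$$\mathbb P_p(E_i^+)+\mathbb P_p(E_i^-)\ge\tau.$$
The walk of length zero shows that $\mathbb P_p(E_0^+)\ge p$ and $\mathbb P_p(E_n^-)\ge p$.

Take the largest $i<n$ with $\mathbb P_p(E_i^+)\ge\tau/2$. Then $\mathbb P_p(E_{i+1}^-)\ge\tau/2$. By the Harris inequality, both events occur with probability at least $\tau^2/4$.

In that case, the two walks and the edge $v_iv_{i+1}$ form a loop of open vertices that avoids $D$ and has non-zero winding number around $z$. By (P2), no infinite closed cluster then meets $D$. The bound $\tau^2/4$ does not depend on $D$. Letting $D$ exhaust the plane contradicts the almost sure existence of an infinite closed cluster.

This proves Theorem 3, and with it Theorem 1. ∎

## 7. Proof of Proposition 4

Start with the 7-regular triangulation, a vertex $o$, and radii $r_0<r_1<\cdots$ to be chosen. Distances below refer to this triangulation. For each odd $k$, subdivide with 40 new vertices every edge whose two ends are at distance in $[r_k,r_{k+1}]$ from $o$.

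The resulting mosaic $M$ has bounded degrees and face sizes. It is quasi-isometric to the original triangulation, so it is non-amenable. Put $n_k=r_{k+1}-r_k$.

For odd $k$, consider density $0.95$. Counting paths shows that an open path of $M$ crosses the $k$th annulus with probability at most
$$7^{r_k}(7\cdot0.95^{40})^{n_k}\le7^{r_k}\,0.9^{\,n_k}.$$

For even $k$, consider density $0.1$. Vertices at distance in $[r_k+2,r_{k+1}-2]$ have only their seven original neighbours in $M_*$. So an open path of $M_*$ crosses the $k$th annulus with probability at most
$$7^{r_k+2}\,0.7^{\,n_k-4}.$$

Choose the $n_k$ successively so large that both bounds tend to 0. An infinite path crosses all but finitely many annuli, so $p_c(M)\ge0.95$ and $p_c(M_*)\ge0.1$. Since $p_u(M)\ge p_c(M)$, the proposition follows. ∎

## References

[ADA] M. Aizenman, B. Duplantier, A. Aharony, Path-crossing exponents and the external perimeter in 2D percolation, *Phys. Rev. Lett.* 83 (1999).

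[B] I. Benjamini, Percolation and coarse conformal uniformization, arXiv:1510.05196.

[BNP] I. Benjamini, A. Nachmias, Y. Peres, Is the critical percolation probability local?, *Probab. Theory Related Fields* 149 (2011).

[BS1] I. Benjamini, O. Schramm, Percolation beyond $\mathbb Z^d$, many questions and a few answers, *Electron. Commun. Probab.* 1 (1996), 71–82.

[BS2] I. Benjamini, O. Schramm, Percolation in the hyperbolic plane, *J. Amer. Math. Soc.* 14 (2001), 487–507.

[C] S. Carstens, Non-coexistence of infinite clusters in two-dimensional dependent site percolation, arXiv:1103.0901.

[CS] V. Chvátal, D. Sankoff, Longest common subsequences of two random sequences, *J. Appl. Probab.* 12 (1975), 306–315.

[GHZ] A. Glazman, M. Harel, N. Zelesko, Planar percolation and the loop O(n) model, arXiv:2508.20917.

[GL] G. R. Grimmett, Z. Li, Hyperbolic site percolation, arXiv:2203.00981.

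[GP] A. Georgakopoulos, C. Panagiotis, Analyticity results in Bernoulli percolation, arXiv:1811.07404.

[HP] J. Haslegrave, C. Panagiotis, Site percolation and isoperimetric inequalities for plane graphs, arXiv:1905.09723.

[HS] Z.-X. He, O. Schramm, Hyperbolic and parabolic packings, *Discrete Comput. Geom.* 14 (1995), 123–149.

[L1] Z. Li, Planar site percolation on semi-transitive graphs, arXiv:2304.01431.

[L2] Z. Li, Planar site percolation, end structure, and the Benjamini–Schramm conjecture, arXiv:2601.09958.

[Lu] G. S. Lueker, Improved bounds on the average length of longest common subsequences, *J. ACM* 56 (2009), article 17.

[P] R. Peled, On the site percolation threshold of circle packings and planar graphs, arXiv:2001.10855.

[SE] M. F. Sykes, J. W. Essam, Exact critical percolation probabilities for site and bond problems in two dimensions, *J. Math. Phys.* 5 (1964), 1117–1127.
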